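\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}[section]
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Extending Vassiliev Invariants to Virtual Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Vassiliev invariant of classical knots, with values in any abelian group, extends to a Vassiliev invariant of virtual knots in the sense of Kauffman, with no increase in degree. The same holds for knotoids. The extension comes from an explicit linear retraction of virtual knots onto classical knots, in which a crossing is kept or deleted according to the homotopy class of its loop. Using these classes in a $3$-manifold, we also show that virtual diagrams cannot lower the unknotting number of a classical knot, and that a classical knot which is virtually ribbon is ribbon.
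\end{abstract}

\maketitle

\section{Introduction}

Virtual knots were introduced by L.H.~Kauffman \cite{Ka1}. They can be regarded as knot diagrams on closed surfaces, taken up to the addition and removal of empty handles. Two classical knots that are equivalent as virtual knots are already isotopic \cite{GPV,Ku}. This fact gives no information about crossing changes, because switching a crossing in a virtual diagram of a classical knot can produce a knot that is not classical. We may therefore ask whether the two main structures built from crossing changes, the Vassiliev filtration and the unknotting number, are altered when virtual diagrams are admitted. We show that neither is.

The first question is the \textit{extension problem}: is every Vassiliev invariant of classical knots the restriction of one of virtual knots? There are two notions of finite type for virtual knots. Kauffman's \cite{Ka1} repeats the classical definition by crossing changes. The notion of M.~Goussarov, M.~Polyak and O.~Viro \cite{GPV} is more restrictive, and they conjectured that every classical invariant extends to long virtual knots in their sense. Extensions are known for particular families, such as the coefficients of the Jones polynomial \cite{Ka1} and, for long knots, those of the Conway polynomial \cite{CKR}. Quantum invariants extend when the diagrams carry a rotational structure \cite{Ka3,Br}, but there are Vassiliev invariants that do not come from semisimple Lie algebras \cite{Vo}. To our knowledge the general problem has been open for both notions. We solve it for Kauffman's notion, for closed knots as well as long ones, and over the integers. We do not prove the stronger conjecture of \cite{GPV}.

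The second question is one of several that compare a classical minimum with its virtual counterpart; see \cite{FIKM} for problems of this kind. V.O.~Manturov \cite{Ma} showed that virtual diagrams do not lower the crossing number. H.U.~Boden and M.~Nagel \cite{BN} showed that a classical knot is slice if it is virtually slice. For the unknotting number, equality was known when it is forced by a lower bound that survives in the virtual theory, such as the Rasmussen invariant \cite{DKK}. We prove it for all knots.

Our construction is related to an idea in the work of N.~G\"ug\"umc\"u and Kauffman on knotoids \cite{GK}. They attach a handle to a classical diagram by the virtual closure, and they study each crossing through the loop that begins and ends there. The weight of the crossing in the affine index polynomial \cite{Ka2} is an intersection number of this loop. It depends only on the underlying curve, so a crossing change does not affect whether it vanishes. We allow any number of handles and take the homotopy class of the loop as the weight. Homotopy-valued indices are not new; for knotoids see \cite{Ni}. Deleting crossings by passing to a covering space goes back to V.~Turaev \cite{Tu2}, and Manturov \cite{Ma} deleted crossings by parity to project virtual knots to classical knots. The difficulty for us is to respect crossing changes and stabilization at the same time. We do this by using all the possible destabilizations of a surface together, in an inclusion--exclusion sum.

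The second section recalls what we need about virtual knots, knotoids and Vassiliev invariants. The third section introduces the weights and a family of subgroups of a surface group, all of whose finite intersections define covers of smaller genus.

In the fourth section we construct the retraction and solve the extension problem (Theorem \ref{thm:main} and Corollary \ref{cor:extend}). For the virtual closure of a knotoid, the retraction keeps exactly the crossings of affine weight zero.

In the fifth section we carry out an entire sequence of virtual moves inside one $3$-manifold. This gives the results on the unknotting number and on ribbon knots (Corollaries \ref{cor:unknot} and \ref{cor:ribbon}). The last section lists some questions that remain.

\section{Virtual Knots and Virtual Knotoids}

All knots, links and manifolds are oriented, and homeomorphisms between manifolds preserve orientation.

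\subsection{Diagrams on surfaces}

The \textit{Gauss diagram} of a diagram records the order in which its classical crossings are met, together with their signs and their over/under data. A \textit{virtual knot} is a class of Gauss diagrams on a circle under the Reidemeister moves. Replacing the circle by an interval gives \textit{virtual knotoids}. A \textit{classical knotoid} is a class of open-ended diagrams in $S^2$, under isotopy and the Reidemeister moves performed away from the endpoints \cite{Tu1}.

A \textit{drawing} of a Gauss diagram $\Gamma$ on a surface is a diagram on that surface, with classical crossings only, whose Gauss diagram is $\Gamma$. We use two standard facts; see \cite{KK,CKS}, and \cite[Section 3]{GK} for knotoids.

\begin{enumerate}
\item[(F1)] The Gauss diagram determines a regular neighborhood $N$ of any drawing, together with the diagram in it, up to homeomorphism. Filling the boundary circles of $N$ with disks gives the \textit{Carter surface}. For a knot or knotoid, the genus of this surface is called the \textit{genus} of $\Gamma$. It is the least genus of a closed surface on which $\Gamma$ can be drawn, and crossing changes preserve it.
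\item[(F2)] Two Gauss diagrams that differ by one Reidemeister move can be drawn on the same closed connected surface so that the drawings differ by that move inside a disk.
\end{enumerate}

By (F1), a Gauss diagram $\Gamma$ of genus zero has a unique drawing on $S^2$ up to homeomorphism. It therefore determines a classical knot or knotoid, which we denote by $[\Gamma]$.

\begin{lem}\label{lem:curve}
Let $D$ be a knot or knotoid diagram on a closed connected surface $\Sigma$. Then either $(\Sigma,D)$ is homeomorphic to the drawing on the Carter surface, or $\Sigma$ contains a nonseparating simple closed curve disjoint from $D$.
\end{lem}

\begin{proof}
Let $N$ be a regular neighborhood of $D$. If all the complementary components of $N$ are disks, we are in the first case. A complementary component of positive genus contains a nonseparating curve. Finally, suppose that a complementary component has at least two boundary circles. Since $N$ is connected, each of these circles is nonseparating in $\Sigma$.
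\end{proof}

\subsection{Vassiliev invariants}

Let $\K$ be the set of classical knots and $\V$ the set of virtual knots. We write $\Z\K$ and $\Z\V$ for the free abelian groups on these sets. If $T$ is a set of classical crossings of a diagram $D$, let $D^T$ be the diagram obtained by switching the crossings in $T$. For a set $S$ of classical crossings we put
\[
\langle D,S\rangle=\sum_{T\subseteq S}(-1)^{|T|}D^T .
\]
Up to sign, this is the usual resolution of a singular diagram with double points at $S$. Let $J_n\subseteq\Z\K$ be the subgroup generated by the elements $\langle D,S\rangle$ with $D$ classical and $|S|=n$. Let $J_n^v\subseteq\Z\V$ be defined in the same way, with $D$ virtual.

\begin{definition}
Let $A$ be an abelian group. A function $\K\to A$ is a \textit{Vassiliev invariant of degree at most $n$} if its linear extension vanishes on $J_{n+1}$. A function $\V\to A$ is a \textit{Vassiliev invariant of degree at most $n$} if its linear extension vanishes on $J^v_{n+1}$.
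\end{definition}

The second of these definitions is Kauffman's \cite{Ka1}. The definition in \cite{GPV} makes the crossings of $T$ virtual instead of switching them, and it gives a smaller class of invariants.

The definitions above apply without change to knotoids. In Sections 3 and 4, the word \textit{diagram} may be read either as knot diagram throughout or as knotoid diagram throughout, with $\K$ and $\V$ understood accordingly.

\section{Weights of Crossings}

In this section $\Sigma$ is a closed connected surface of genus $g\geq1$. We denote its universal cover by $p:\widetilde\Sigma\to\Sigma$ and the group of deck transformations by $\pi$.

\subsection{Weights and lifted diagrams}

Let $D$ be a knot diagram on $\Sigma$. Parametrize it by a map $f:\R\to\Sigma$ of period $1$ such that $f(0)$ is not a crossing, and choose a lift $\tilde f:\R\to\widetilde\Sigma$. There is a unique $\gamma\in\pi$ such that
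\[
\tilde f(t+1)=\gamma\tilde f(t)\qquad\text{for all }t.
\]
For a knotoid diagram we parametrize by $[0,1]$, choose a lift $\tilde f$, and put $\gamma=1$.

\begin{definition}
Let $c$ be the crossing of $D$ that is met at the times $0<s<t<1$. The \textit{weight} of $c$ is the element $w(c)\in\pi$ such that $\tilde f(t)=w(c)\tilde f(s)$.
\end{definition}

Thus $w(c)$ is the homotopy class of the loop at $c$. Neither $\gamma$ nor the weights depend on the over/under data.

Let $G$ be a subgroup of $\pi$ that contains $\gamma$, and put $\Sigma_G=\widetilde\Sigma/G$. The map $\tilde f$ descends to a curve on $\Sigma_G$ that covers $D$ once. Each double point of this curve lies over a crossing of $D$ and inherits its over/under data. We obtain a diagram $D_G$ on $\Sigma_G$. Let
\[
X_G=\{\,c : w(c)\in G\,\}.
\]
Note that $X_{G\cap H}=X_G\cap X_H$.

\begin{lem}\label{lem:lift}
\begin{enumerate}
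\item The Gauss diagram of $D_G$ is obtained from that of $D$ by deleting the crossings that are not in $X_G$.
\item Suppose that $D'$ is obtained from $D$ by a Reidemeister move on $\Sigma$, and that its lift is chosen by lifting the move. Then $D$ and $D'$ have the same element $\gamma$, and $D'_G$ is obtained from $D_G$ by a Reidemeister move or by an isotopy of $\Sigma_G$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\pi$ acts freely. Hence $\tilde f(s)$ and $w(c)\tilde f(s)$ have the same image in $\Sigma_G$ exactly when $w(c)\in G$. This proves (1).

A Reidemeister move is a homotopy of the curve, and $\gamma$ stays constant when the homotopy is lifted. The move takes place in a disk whose preimage in $\Sigma_G$ is a disjoint union of copies of that disk. Each strand of the move appears in exactly one of the copies. If all the strands appear in the same copy, the same move takes place there. Otherwise each copy contains a proper subset of the strands. A Reidemeister move restricted to a proper subset of its strands is an isotopy, and (2) follows.
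\end{proof}

Since $D_G$ is defined by $\tilde f$ and $G$, the set $X_G$ is unchanged if the starting point is moved along the curve. Replacing $\tilde f$ by another lift conjugates $\gamma$ and all the weights by one element of $\pi$.

\subsection{Cutting subgroups}

\begin{definition}
A subgroup of $\pi$ is a \textit{cutting subgroup} if it is the stabilizer of a component of $p^{-1}(\Sigma\setminus\alpha)$, for some nonseparating simple closed curve $\alpha\subset\Sigma$.
\end{definition}

These are the conjugates of the subgroups $\pi_1(\Sigma\setminus\alpha)$. The family of cutting subgroups is preserved by conjugation and by homeomorphisms of surfaces. An isotopy of $\alpha$ does not change the subgroups that it defines, because an ambient isotopy of $\Sigma$ lifts to a $\pi$-equivariant isotopy of $\widetilde\Sigma$.

\begin{lem}\label{lem:genus}
Let $G=G_1\cap\dots\cap G_r$, where $r\geq1$ and each $G_i$ is a cutting subgroup. Then every compact subsurface of $\Sigma_G$ has genus less than $g$.
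\end{lem}

\begin{proof}
If $G$ is trivial or infinite cyclic, then $\Sigma_G$ is a plane or an open annulus, and the statement holds. This settles the case $g=1$, in which each $G_i$ is infinite cyclic.

Let $g\geq2$, and give $\Sigma$ a hyperbolic metric. We may assume that $G_i$ is the stabilizer of a component $R_i$ of $p^{-1}(\Sigma\setminus\alpha_i)$, where $\alpha_i$ is a nonseparating simple closed geodesic. The set $R_i$ is open and convex. The components of its complement are closed half-planes. We distinguish two cases.

Suppose first that $R_1\cap\dots\cap R_r$ is empty. Let $j$ be the least index for which $R_1\cap\dots\cap R_j$ is empty. Then $R'=R_1\cap\dots\cap R_{j-1}$ is a nonempty convex set disjoint from $R_j$, so it lies in one of the complementary half-planes of $R_j$. The group $G$ preserves both $R'$ and $R_j$. It therefore preserves this half-plane and the geodesic that bounds it. Hence $G$ is trivial or infinite cyclic, and we are done.

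Suppose now that $R=R_1\cap\dots\cap R_r$ is nonempty. Being convex, $R$ is a component of the $\pi$-invariant set
\[
\widetilde\Sigma\setminus p^{-1}(\alpha_1\cup\dots\cup\alpha_r).
\]
A deck transformation that carries one point of $R$ into $R$ must preserve every $R_i$, and so it belongs to $G$. It follows that $R/G$ embeds in $\Sigma\setminus\alpha_1$, which has genus $g-1$. The intersection form on $H_1(R/G)$ therefore has rank at most $2g-2$.

Since $R$ is contractible, the open embedding $R/G\subseteq\Sigma_G$ is a homotopy equivalence. Thus the intersection form on $H_1(\Sigma_G)$ also has rank at most $2g-2$. A subsurface of genus $g$ or more would force this rank to be at least $2g$.
\end{proof}

\section{The Extension of Vassiliev Invariants}

\subsection{The retraction}

We shall assign an element $\varphi(\Gamma)\in\Z\K$ to every Gauss diagram $\Gamma$, by induction on the genus. For a diagram $D$ on any surface, $\varphi(D)$ stands for the value of $\varphi$ on the Gauss diagram of $D$. In genus zero we put
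\[
\varphi(\Gamma)=[\Gamma].
\]

Let $g\geq1$, and assume that $\varphi$ has been defined on Gauss diagrams of genus less than $g$. Let $D$ be any diagram on a closed connected surface $\Sigma$ of genus $g$, and fix a lift of $D$.

\begin{definition}
A finite list $G_1,\dots,G_r$ of cutting subgroups containing $\gamma$ is \textit{complete for $D$} if, for every cutting subgroup $G$ containing $\gamma$, there is an index $j$ with $X_G\subseteq X_{G_j}$.
\end{definition}

Complete lists exist, since there are only finitely many sets of crossings. If no cutting subgroup contains $\gamma$, the empty list is complete. For a nonempty set of indices $I$ we write $G_I=\bigcap_{i\in I}G_i$. By Lemma \ref{lem:genus} and (F1), the Gauss diagram of $D_{G_I}$ has genus less than $g$. So for a complete list we can form the sum
\begin{equation}\label{eq:def}
\varphi_\Sigma(D)=\sum_{\emptyset\neq I\subseteq\{1,\dots,r\}}(-1)^{|I|+1}\,\varphi(D_{G_I}).
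\end{equation}

\begin{lem}\label{lem:list}
The sum \eqref{eq:def} depends only on the homeomorphism type of the pair $(\Sigma,D)$.
\end{lem}

\begin{proof}
We first show that it does not depend on the complete list. Add to the list a further cutting subgroup $G_0$ containing $\gamma$, and choose $j\geq1$ with $X_{G_0}\subseteq X_{G_j}$. The new terms of the sum are those whose index set contains $0$. Group them in pairs $I$ and $I\cup\{j\}$, where $0\in I$ and $j\notin I$. For such a pair,
\[
X_{G_{I\cup\{j\}}}=X_{G_I}\cap X_{G_j}=X_{G_I}.
\]
By Lemma \ref{lem:lift}(1), the two lifted diagrams have the same Gauss diagram. They occur with opposite signs, so the new terms cancel. Any two complete lists now give the same sum, since each gives the same sum as their concatenation.

A change of the lift of $D$ conjugates $\gamma$ and the weights. A homeomorphism induces an isomorphism of deck groups that matches $\gamma$ and the weights, for suitable lifts. In both cases cutting subgroups correspond to cutting subgroups, and the sets $X_G$ correspond. Hence the sum is unchanged.
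\end{proof}

We complete the inductive definition as follows. If $\Gamma$ has genus $g$, let $D$ be its drawing on the Carter surface $\Sigma$, and put $\varphi(\Gamma)=\varphi_\Sigma(D)$.

The next lemma shows that empty handles have no effect on the formula.

\begin{lem}\label{lem:stable}
For every diagram $D$ on a closed connected surface $\Sigma$ of positive genus, we have $\varphi_\Sigma(D)=\varphi(D)$.
\end{lem}

\begin{proof}
If $\Sigma$ is the Carter surface of $D$, this is the definition. Otherwise, by Lemma \ref{lem:curve}, there is a nonseparating curve $\alpha$ disjoint from $D$. The image of $\tilde f$ is connected, so it lies in a single component $R$ of $p^{-1}(\Sigma\setminus\alpha)$. Let $G$ be the stabilizer of $R$.

The element $\gamma$ and each weight $w(c)$ carry a point of $R$ into $R$, and so they all belong to $G$. Thus $X_G$ contains every crossing, and the list consisting of $G$ alone is complete. By Lemma \ref{lem:list}, $\varphi_\Sigma(D)=\varphi(D_G)$. Finally, $D_G$ and $D$ have the same Gauss diagram by Lemma \ref{lem:lift}(1).
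\end{proof}

\begin{prop}\label{prop:inv}
The function $\varphi$ is invariant under the Reidemeister moves.
\end{prop}

\begin{proof}
By (F2) it is enough to consider diagrams $D$ and $D'$ that differ by a move on a closed connected surface $\Sigma$. We use induction on the genus $g$ of $\Sigma$. If $g=0$, the two diagrams represent the same element of $\K$.

Let $g\geq1$, and choose the lifts as in Lemma \ref{lem:lift}(2). Concatenating a complete list for $D$ with one for $D'$ gives a list that is complete for both. For each $I$, the diagrams $D_{G_I}$ and $D'_{G_I}$ differ by an isotopy or by a Reidemeister move. In the first case they have the same Gauss diagram. In the second case, both diagrams and the disk of the move lie in a compact connected subsurface of $\Sigma_{G_I}$. This subsurface has genus less than $g$ by Lemma \ref{lem:genus}. After filling its boundary circles with disks, we can apply the induction hypothesis.

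In both cases $\varphi(D_{G_I})=\varphi(D'_{G_I})$. Hence $\varphi_\Sigma(D)=\varphi_\Sigma(D')$, and the statement follows from Lemma \ref{lem:stable}.
\end{proof}

Proposition \ref{prop:inv} shows that $\varphi$ induces a homomorphism
\[
\Phi:\Z\V\longrightarrow\Z\K .
\]

\begin{thm}\label{thm:main}
The homomorphism $\Phi$ satisfies $\Phi(K)=K$ for every classical knot $K$, and $\Phi(J^v_n)=J_n$ for every $n\geq0$. The same statements hold for knotoids.
\end{thm}

\begin{proof}
The first statement is the definition of $\varphi$ in genus zero. It implies that $J_n\subseteq\Phi(J_n^v)$.

For the reverse inclusion, let $D$ be a diagram drawn on its Carter surface $\Sigma$, and let $S$ be a set of $n$ crossings of $D$. We prove that $\Phi\langle D,S\rangle\in J_n$ by induction on the genus $g$ of $\Sigma$. For $g=0$ this is the definition of $J_n$.

Let $g\geq1$. The diagrams $D^T$, for $T\subseteq S$, have the same underlying curve on $\Sigma$. With a common lift they have the same element $\gamma$ and the same weights. So one list $G_1,\dots,G_r$ is complete for all of them. By \eqref{eq:def},
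\[
\Phi\langle D,S\rangle=\sum_{I\neq\emptyset}(-1)^{|I|+1}\sum_{T\subseteq S}(-1)^{|T|}\,\varphi\big((D^T)_{G_I}\big).
\]
Fix $I$ and consider the inner sum. If some crossing $c\in S$ is not in $X_{G_I}$, then switching $c$ has no effect on the lifted diagram, and the terms cancel in pairs. If $S\subseteq X_{G_I}$, the inner sum is $\Phi\langle D_{G_I},S\rangle$. The Gauss diagram of $D_{G_I}$ has genus less than $g$, so this element lies in $J_n$ by the induction hypothesis.
\end{proof}

\begin{cor}\label{cor:extend}
Every Vassiliev invariant of classical knots of degree at most $n$, with values in any abelian group, is the restriction of a Vassiliev invariant of virtual knots of degree at most $n$. It also extends in this way to long virtual knots. Every Vassiliev invariant of classical knotoids of degree at most $n$ is the restriction of one of virtual knotoids of degree at most $n$.
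\end{cor}

\begin{proof}
If $v$ vanishes on $J_{n+1}$, then $v\circ\Phi$ vanishes on $J^v_{n+1}$ and agrees with $v$ on $\K$. For long virtual knots we first close the knot, which commutes with crossing changes.
\end{proof}

In particular, each homogeneous part of the Kontsevich integral extends to virtual knots. We also see that virtual singular knots impose no new relations on classical knots.

\begin{cor}
For every $n$ we have $J^v_n\cap\Z\K=J_n$, and $\Z\K/J_n$ is a direct summand of $\Z\V/J^v_n$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, $\Phi$ induces a left inverse of the natural map $\Z\K/J_n\to\Z\V/J_n^v$.
\end{proof}

\subsection{Genus one and the virtual closure}

On a torus the cutting subgroups are the maximal cyclic subgroups of $\pi\cong\Z^2$. Every lifted diagram in \eqref{eq:def} has genus zero, so the formula can be written out directly.

\begin{example}
Suppose that $\gamma$ is nontrivial. It lies in exactly one maximal cyclic subgroup $G$, and $\Phi(D)=[D_G]$. A crossing is kept exactly when its loop has intersection number zero with $D$. Up to sign, this intersection number is the weight of the crossing in the affine index polynomial \cite{Ka2,GK}.

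The virtual closure of a classical knotoid diagram is a knot diagram on a torus that runs once over the added handle \cite{GK}. Its class $\gamma$ is therefore nontrivial. Thus $\Phi$ sends the virtual closure to the classical knot formed by the crossings of affine weight zero. For instance, the two crossings of the virtual trefoil have weights $\pm1$, and its image is the unknot.
\end{example}

\begin{example}
Suppose that $D$ is null-homotopic on the torus, so that every maximal cyclic subgroup contains $\gamma$. Two distinct such subgroups intersect trivially. Let $D_1$ be the lift of $D$ to the plane. Then \eqref{eq:def} becomes
\[
\Phi(D)=[D_1]+\sum_G\big([D_G]-[D_1]\big),
\]
where $G$ runs over all maximal cyclic subgroups. Only finitely many terms are nonzero.

If $D$ misses an essential simple closed curve, then the Gauss diagram of $D$ has genus zero, and the sum reduces to $[D]$. The curve that is missed may have any slope. This explains why the lift to the universal cover is not enough, and why every slope has to appear in the formula.
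\end{example}

\begin{rem}
The coefficients of $\Phi(D)$ need not add up to $1$. For example, $\Phi(D)=0$ if $D$ lies on a surface of positive genus and no cutting subgroup contains $\gamma$. The extension $v\circ\Phi$ may therefore differ from extensions of $v$ that are already known.
\end{rem}

\begin{rem}
The construction does not use the fact that $\K\to\V$ is injective, and Theorem \ref{thm:main} gives another proof of it. For knots this fact is due to \cite{GPV}; see also \cite{Ku}. For knotoids it was conjectured in \cite{GK} and proved in \cite{GKa}.
\end{rem}

\section{The Unknotting Number and Ribbon Knots}

The map $\Phi$ can turn one crossing change into a signed sum of several, so it does not control the unknotting number. For that purpose we take the weights in the fundamental group of a $3$-manifold.

\subsection{Movies}

\begin{definition}
A \textit{virtual movie} is a finite sequence of virtual link diagrams in which each step is one of the following: a Reidemeister move, a detour move, a crossing change, an oriented saddle move, or the birth or death of a small circle disjoint from the rest of the diagram. The movie is \textit{classical} if no virtual crossings occur in it.

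The \textit{trace} of a movie is the abstract surface swept out by the components. Births, saddles and deaths contribute handles of index $0$, $1$ and $2$, and the other steps contribute products. A movie from a knot to a knot is \textit{annular} if its trace is an annulus.
\end{definition}

We shall need the following fact. Boden and Nagel \cite{BN} used it for the same purpose of returning from a $3$-manifold to $S^3$.

\begin{lem}\label{lem:embed}
Let $M$ be a closed connected oriented $3$-manifold. Every compact subset of the universal cover $\widetilde M$ has an open neighborhood that embeds in $S^3$ by an orientation-preserving map.
\end{lem}

\begin{proof}
Write $M$ as a connected sum of prime manifolds. By the geometrization theorem, the universal cover of each summand is $S^3$, $\R^3$ or $S^2\times\R$; see \cite{AFW}. Each of these embeds in $S^3$. The manifold $\widetilde M$ is obtained from copies of these covers by removing open balls and gluing along spheres in the pattern of a tree.

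A compact subset lies in the interior of the union of the pieces in some finite subtree. Fill the boundary spheres of this union with balls. The result is a finite connected sum of open subsets of $S^3$, and so it embeds in $S^3$. Composing with a reflection if necessary, we obtain an orientation-preserving embedding.
\end{proof}

\begin{thm}\label{thm:movie}
Let $K$ and $K'$ be classical knots. Suppose that there is an annular virtual movie from $K$ to $K'$ with $b$ births, $s$ saddles, $d$ deaths and $n$ crossing changes. Then there is an annular classical movie from $K$ to $K'$ with $b$ births, $s$ saddles, $d$ deaths and at most $n$ crossing changes.
\end{thm}

\begin{proof}
We may assume that the movie begins and ends with classical diagrams. Detour moves do not change the Gauss diagram. Number the remaining steps from $1$ to $m$.

We first draw each step on a surface of its own. The $i$th step takes place in a disk that contains no virtual crossings. Outside this disk, replace the diagram by a ribbon neighborhood of it, in which the two bands at each virtual crossing are disjoint. Fill the boundary circles of the resulting surface, and take a connected sum of its components away from the diagram and the disk. We obtain a closed connected surface $\Sigma_i$ with two diagrams $D_i^-$ and $D_i^+$ that differ by the $i$th step.

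Let $\Sigma_0$ and $\Sigma_{m+1}$ be spheres. Let $D_0^+\subset\Sigma_0$ and $D_{m+1}^-\subset\Sigma_{m+1}$ be the first and last diagrams of the movie. For $0\leq i\leq m$, the diagrams $D_i^+$ and $D_{i+1}^-$ have the same Gauss diagram. By (F1), we can identify their regular neighborhoods with one surface $N_i$ so that the diagrams agree. This surface is nonempty, because the trace is connected.

Next we assemble the surfaces. Take the disjoint union of the manifolds $\Sigma_i\times[0,1]$. For each $i\leq m$ attach a column $N_i\times[0,1]$, by gluing its bottom to $N_i\subseteq\Sigma_i\times\{1\}$ and its top to $N_i\subseteq\Sigma_{i+1}\times\{0\}$. The product orientations agree, and the result is a compact connected oriented $3$-manifold. Fill each of its boundary components with a handlebody to obtain a closed manifold $M$.

The spheres $\Sigma_0\times\{0\}$ and $\Sigma_{m+1}\times\{1\}$ are filled with balls. Together with $\Sigma_0\times[0,1]$ and $\Sigma_{m+1}\times[0,1]$, these form two balls $B$ and $B'$ in $M$. The diagram $D_0^+$ defines a knot of type $K$ in $B$, and $D_{m+1}^-$ defines a knot of type $K'$ in $B'$.

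The whole movie can now be performed in $M$. The link defined by $D_i^+$ lies in $N_i\times[0,1]\subseteq\Sigma_i\times[0,1]$. It slides through the column, by an isotopy, to the link defined by $D_{i+1}^-$. The next step then takes place inside $\Sigma_{i+1}\times[0,1]$. In this way we pass from the knot in $B$ to the knot in $B'$ by isotopies, $n$ crossing changes, $s$ moves along embedded bands, $b$ births and $d$ deaths. Each circle that is born or dies bounds a disk disjoint from the rest of the link at that time.

This process defines a map $h:A\to M$, where $A$ is the trace. The first boundary circle of the annulus $A$ generates $\pi_1(A)$, and it is mapped into the ball $B$. Hence $h$ lifts to a map $\tilde h:A\to\widetilde M$.

At any time when the link in $M$ is embedded, its lift is embedded as well. The bands and the disks lift together with the link, and they meet the lifted link only where they met the link in $M$. So every isotopy, saddle, birth and death lifts to a move of the same kind.

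At the moment of a crossing change, two points $x,y\in A$ have the same image under $h$. Its weight is the deck transformation $w$ with $\tilde h(y)=w\,\tilde h(x)$. If $w=1$, the lifted link undergoes a crossing change. If $w\neq1$, the two strands lie in different sheets, and the lifted link moves by an isotopy. Thus at most $n$ crossing changes take place in $\widetilde M$.

The first lifted knot lies in a lift of $B$, where it has type $K$. The last one is connected, so it lies in a single lift of $B'$, where it has type $K'$. These two balls, the image of $\tilde h$, and the lifted bands and disks form a compact subset of $\widetilde M$. By Lemma \ref{lem:embed}, a neighborhood of this subset embeds in $S^3$ preserving orientation. All orientation-preserving embeddings of a ball in $S^3$ are isotopic, so the images of the two knots have types $K$ and $K'$.

We have obtained a sequence of moves in $S^3$ with the required numbers of each kind and with trace $A$. Before each move, shrink its band, its disk or the ball containing its crossing change by an isotopy. A generic projection then gives a classical movie.
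\end{proof}

\subsection{Consequences}

The \textit{Gordian distance} between two classical knots is the least number of crossing changes in a sequence of Reidemeister moves and crossing changes that joins them. The \textit{virtual Gordian distance} is defined in the same way, with virtual diagrams allowed at every stage. The two distances to the unknot are the \textit{unknotting number} and the \textit{virtual unknotting number}.

\begin{cor}\label{cor:unknot}
The virtual Gordian distance between two classical knots equals their Gordian distance. In particular, the virtual unknotting number of a classical knot equals its unknotting number.
\end{cor}

\begin{proof}
Every classical movie is a virtual movie, which gives one inequality. The other is Theorem \ref{thm:movie} with $b=s=d=0$.
\end{proof}

A knot is \textit{ribbon} if it is joined to the unknot by an annular classical movie without births or crossing changes. It is \textit{virtually ribbon} if there is a virtual movie with these properties.

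\begin{cor}\label{cor:ribbon}
A classical knot is virtually ribbon if and only if it is ribbon. The least number of saddles needed is the same in the two theories.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:movie} with $b=n=0$.
\end{proof}

It follows that the slice--ribbon conjecture for virtual knots implies the classical one.

\begin{rem}
For $n=0$, Theorem \ref{thm:movie} contains the theorem of Boden and Nagel \cite{BN} that virtually concordant classical knots are concordant. They lift a surface in a $4$-manifold $W\times[0,1]$ to a cover. The additional point here is that the movie itself takes place in a $3$-manifold. This is what allows us to count the moves of each kind, and to obtain crossing changes rather than double points of a surface in dimension four.
\end{rem}

\section{Discussion}

We close with some questions that our arguments leave open.

\begin{enumerate}
\item The conjecture of Goussarov, Polyak and Viro asks for extensions to long virtual knots that are of finite type in their sense. Making a crossing virtual can change the Carter surface and the weights of the other crossings, so the proof of Theorem \ref{thm:main} does not apply to their filtration. \textit{Is there a retraction that respects it?}

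\item The value of $v\circ\Phi$ on a singular virtual knot may depend on the underlying curve, even in the top degree. \textit{Can every rational Vassiliev invariant of degree $n$ be extended so that its value on a virtual knot with $n$ double points depends only on the chord diagram of those points?}

\item The proof of Theorem \ref{thm:movie} uses the fact that the fundamental group of the trace is generated by the first knot. A trace of positive genus need not lift to $\widetilde M$. \textit{Is the virtual slice genus of a classical knot \cite{DKK} always equal to its slice genus?}
\end{enumerate}

\begin{thebibliography}{FIKM}

\bibitem[AFW]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \textit{3-Manifold Groups}, EMS Series of Lectures in Mathematics, European Mathematical Society, 2015.

\bibitem[BN]{BN} H.U.~Boden and M.~Nagel, Concordance group of virtual knots, \textit{Proc. Amer. Math. Soc.} \textbf{145} (2017), 5451--5461.

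\bibitem[Br]{Br} A.~Brochier, Virtual tangles and fiber functors, \textit{J. Knot Theory Ramifications} \textbf{28} (2019).

\bibitem[CKS]{CKS} J.S.~Carter, S.~Kamada and M.~Saito, Stable equivalence of knots on surfaces and virtual knot cobordisms, \textit{J. Knot Theory Ramifications} \textbf{11} (2002), 311--322.

\bibitem[CKR]{CKR} S.~Chmutov, M.C.~Khoury and A.~Rossi, Polyak--Viro formulas for coefficients of the Conway polynomial, \textit{J. Knot Theory Ramifications} \textbf{18} (2009), 773--783.

\bibitem[DKK]{DKK} H.A.~Dye, A.~Kaestner and L.H.~Kauffman, Khovanov homology, Lee homology and a Rasmussen invariant for virtual knots, \textit{J. Knot Theory Ramifications} \textbf{26} (2017), 1741001.

\bibitem[FIKM]{FIKM} R.~Fenn, D.P.~Ilyutko, L.H.~Kauffman and V.O.~Manturov, Unsolved problems in virtual knot theory and combinatorial knot theory, \textit{Banach Center Publ.} \textbf{103} (2014), 9--61.

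\bibitem[GPV]{GPV} M.~Goussarov, M.~Polyak and O.~Viro, Finite-type invariants of classical and virtual knots, \textit{Topology} \textbf{39} (2000), 1045--1068.

\bibitem[GK]{GK} N.~G\"ug\"umc\"u and L.H.~Kauffman, New invariants of knotoids, \textit{European J. Combin.} \textbf{65} (2017), 186--229; arXiv:1602.03579.

\bibitem[GKa]{GKa} N.~G\"ug\"umc\"u and H.~Kayaslan, Virtual knotoids in thickened surfaces, preprint, 2025.

\bibitem[KK]{KK} N.~Kamada and S.~Kamada, Abstract link diagrams and virtual knots, \textit{J. Knot Theory Ramifications} \textbf{9} (2000), 93--106.

\bibitem[Ka1]{Ka1} L.H.~Kauffman, Virtual knot theory, \textit{European J. Combin.} \textbf{20} (1999), 663--690.

\bibitem[Ka2]{Ka2} L.H.~Kauffman, An affine index polynomial invariant of virtual knots, \textit{J. Knot Theory Ramifications} \textbf{22} (2013), 1340007.

\bibitem[Ka3]{Ka3} L.H.~Kauffman, Rotational virtual knots and quantum link invariants, \textit{J. Knot Theory Ramifications} \textbf{24} (2015), 1541008.

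\bibitem[Ku]{Ku} G.~Kuperberg, What is a virtual link?, \textit{Algebr. Geom. Topol.} \textbf{3} (2003), 587--591.

\bibitem[Ma]{Ma} V.O.~Manturov, Parity and projection from virtual knots to classical knots, \textit{J. Knot Theory Ramifications} \textbf{22} (2013), 1350044.

\bibitem[Ni]{Ni} I.~Nikonov, Homotopy index polynomials for knotoids, arXiv:2607.04737.

\bibitem[Tu1]{Tu1} V.~Turaev, Knotoids, \textit{Osaka J. Math.} \textbf{49} (2012), 195--223.

\bibitem[Tu2]{Tu2} V.~Turaev, Cobordism of knots on surfaces, \textit{J. Topol.} \textbf{1} (2008), 285--305.

\bibitem[Vo]{Vo} P.~Vogel, Algebraic structures on modules of diagrams, \textit{J. Pure Appl. Algebra} \textbf{215} (2011), 1292--1339.

\end{thebibliography}

\end{document}
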